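\documentclass[12pt,letterpaper,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pfrac}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}

\title[Chowla's conjecture in characteristic two]{Kloosterman fractions and Chowla's conjecture in characteristic two}
\author{Claude}
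\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chowla's conjecture predicts that the values of the M\"obius function at nearby integers are uncorrelated.
Its analogue for polynomials over a fixed finite field was proved by Sawin and Shusterman when the characteristic is odd and the field is large in terms of the characteristic and the number of shifts.
Here we prove the conjecture over every finite field of characteristic two, including $\F_2$, for any number of shifts and with a power saving.
The proof rests on the fact that certain second differences of the M\"obius function are given by Kloosterman fractions.
The same argument, carried out over the integers, shows that the Kloosterman fractions attached to neighboring lattice points are asymptotically independent.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest ways of stating the prime number theorem is that the M\"obius function $\mu$ has mean value zero.
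Chowla's conjecture \cite{chowla} asserts much more: for any distinct integers $h_1,\ldots,h_k$ we should have
\begin{equation} \label{eq:chowla-Z}
    \sum_{n\leq x} \mu(n+h_1)\cdots\mu(n+h_k) = o(x).
\end{equation}
This is closely tied to the parity problem of sieve theory, and it is a companion to the prime $k$-tuples conjecture.
Tao \cite{tao} proved a logarithmically averaged form of \eqref{eq:chowla-Z} for $k=2$, and Tao and Ter\"av\"ainen \cite{TT} did the same for odd $k$.

There is a parallel conjecture in the ring $\F_q[t]$.
Put $\mu(f)=(-1)^r$ if $f$ is a nonzero constant times a product of $r$ distinct primes (monic irreducible polynomials), and $\mu(f)=0$ otherwise.
If $\M_n$ denotes the set of monic polynomials of degree $n$, then the conjecture is that for fixed $q$ and distinct $h_1,\ldots,h_k\in\F_q[t]$ we have
\begin{equation} \label{eq:chowla-ff}
    \sum_{f\in\M_n} \mu(f+h_1)\cdots\mu(f+h_k) = o(q^n) \qquad \text{as } n\to\infty.
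\end{equation}
The first results concerned the opposite limit, in which $n$ is fixed and $q\to\infty$.
This was treated in 2014 by Carmon and Rudnick \cite{CR} for odd $q$, and a year later by Carmon \cite{carmon} for even $q$.
For fixed $q$, Klurman, Mangerel, and Ter\"av\"ainen \cite{KMT} obtained the analogue of Tao's logarithmically averaged theorem.
Finally, Sawin and Shusterman \cite{SS} proved \eqref{eq:chowla-ff} when $q$ is a power of an odd prime $p$ and $q>p^2k^2e^2$.
They observed that $\mu$ behaves like a quadratic Dirichlet character on polynomials with a fixed derivative, and they bounded the resulting short character sums using \'etale cohomology.

For a given field, the theorem of Sawin and Shusterman covers only finitely many $k$, and it does not apply to prime fields or to characteristic two.
To our knowledge, there has been no field over which \eqref{eq:chowla-ff} is known for all $k$.
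Our first theorem proves the conjecture for all $k$ whenever $q$ is even.

\begin{theorem} \label{thm:chowla}
    Let $q$ be a power of $2$ and let $k\geq 1$.
    There exists $\delta>0$, depending only on $k$, with the following property.
    Suppose that $a_1,\ldots,a_k,h_1,\ldots,h_k\in\F_q[t]$ satisfy
    \[
        a_i\neq 0, \qquad \deg a_i\leq\delta n, \qquad \deg h_i\leq(1+\delta)n, \qquad a_ih_j\neq a_jh_i \quad (i\neq j),
    \]
    and that $\nu_1,\ldots,\nu_k\in\{1,2\}$ are not all equal to $2$.
    Then
    \[
        \sum_{f\in\M_n} \prod_{i=1}^k \mu(a_if+h_i)^{\nu_i} \ll q^{(1-\delta)n},
    \]
    where the implied constant depends only on $q$ and $k$.
\end{theorem}

As a consequence, all sign patterns of the Liouville function $\lambda(f)=(-1)^{\Omega(f)}$ are equally likely.

\begin{corollary} \label{cor:liouville}
    Let $q$ be a power of $2$ and let $k\geq 1$.
    There exists $\delta'>0$, depending only on $k$, such that for any distinct $h_1,\ldots,h_k$ of degree less than $n$ and any $\sigma_1,\ldots,\sigma_k\in\{\pm1\}$,
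    \[
        \#\{f\in\M_n : \lambda(f+h_i)=\sigma_i \text{ for all } i\} = 2^{-k}q^n + O_{q,k}\big(q^{(1-\delta')n}\big).
    \]
\end{corollary}

\begin{remark*}
    The proof gives $\delta=2^{-16k-4}/(200k^2)$, which we have not tried to optimize.
    The method uses characteristic two in an essential way, and the range of the $a_i$ is too small to yield the twin prime conjecture.
\end{remark*}

In characteristic two, every polynomial can be written uniquely as $A^2+tB^2$, so the sum in \eqref{eq:chowla-ff} is a correlation of a function of $(A,B)$ at neighboring points of a lattice of rank two.
We will see that this function is closely related to the Kloosterman fraction $\bar A/B$, where $\bar A$ is the inverse of $A$ modulo $B$.
Our second theorem concerns the corresponding problem over $\Z$.
For coprime positive integers $m$ and $n$, let $\langle m,n\rangle\in\R/\Z$ denote the fraction $\bar m/n$, and write $e(x)=e^{2\pi ix}$.

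\begin{theorem} \label{thm:integers}
    Let $(a_1,b_1),\ldots,(a_k,b_k)$ be distinct points of $\Z^2$ and let $r_1,\ldots,r_k$ be integers, not all zero.
    There exists $\delta>0$, depending only on $k$, such that as $X\to\infty$,
    \[
        \sideset{}{^*}\sum_{X<m,n\leq 2X} e\Big( \sum_{i=1}^k r_i\langle m+a_i,n+b_i\rangle \Big) \ll X^{2-\delta}.
    \]
    Here the star restricts the sum to pairs with $\gcd(m+a_i,n+b_i)=1$ for all $i$, and the implied constant depends on the $a_i$, $b_i$, and $r_i$.
\end{theorem}

By Weyl's criterion, the $k$ fractions are jointly equidistributed whenever the starred pairs have positive density.
The case $k=1$ is classical, and much more is known in that case (see \cite{DFI}).
When all of the $b_i$ are equal, the theorem follows from Weil's bound.
In general, the sum over $m$ has length $X$ and modulus as large as $X^k$, so it is far too short to be completed.

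The proof of Theorem~\ref{thm:chowla} has three steps.
\begin{enumerate}
    \item For fixed $B$, we write $\mu(A^2+tB^2)$ as a product of local factors, one for each prime dividing $B$ and one at infinity.
    The factor at a prime power $D$ is a polynomial phase of bounded degree on each residue class modulo $D$.
    \item If $B$ and its shifts all have a factor of suitable size, then the $q$-analogue of van der Corput's method removes every local factor but one, and Weil's bound applies to the one that remains.
    \item The polynomials for which $B$ has no such factor are too numerous to discard.
    However, we may multiply by any $\kappa=1+tj^2$, which replaces $B$ by $B+jA$.
    These are pairwise independent as $j$ varies, and almost every polynomial has its share of good values of $j$.
\end{enumerate}
Several of the ingredients have a long history.
The idea of fixing the derivative is taken from \cite{SS}.
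The formula in the first step starts from the theorem of Stickelberger and Swan \cite{swan}, and we follow Conrad, Conrad, and Gross \cite{CCG} in lifting to characteristic zero and applying the residue theorem; they used this method to study the periodicity of $\mu$ along inseparable polynomials.
The differencing in the second step goes back to Heath-Brown \cite{HB1,HB2} and to Graham and Ringrose \cite{GR}.
The variance computation in the third step is of Tur\'an--Kubilius type, as in \cite{katai}.

The paper is organized as follows.
In Section~\ref{sec:mobius} we prove the formula for $\mu$ and compute the differences of the local factors.
In Section~\ref{sec:directions} we deduce Theorem~\ref{thm:chowla} and Corollary~\ref{cor:liouville} from an estimate for sums over certain cosets, and that estimate is proved in Section~\ref{sec:vdc}.
Finally, Section~\ref{sec:integers} contains the proof of Theorem~\ref{thm:integers}.

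\section{The M\"obius function in characteristic two} \label{sec:mobius}

In Sections~\ref{sec:mobius}--\ref{sec:vdc}, $q$ is a power of $2$ and $\psi(x)=(-1)^{\Tr_{\F_q/\F_2}x}$.
We write $|D|=q^{\deg D}$, and $D\,\|\,B$ means that $D$ divides $B$ and is coprime to $B/D$.
Each $g\in\F_q[t]$ has a unique expression $g=A^2+tB^2$.
Since $g'=B^2$, the polynomial $g$ is squarefree if and only if $(A,B)=1$.
In this section we fix $B$ with $\deg B\geq 1$ and study $\mu(g)$ as a function of $A$.

\subsection{A residue formula}

Let $u=A/B$ and define the differential
\begin{equation} \label{eq:eta}
    \eta = \left( \frac{t\,u'^3}{u} + \frac{t^2u'^3}{u^3} + \frac{t^3u'^3}{u^5} + \frac{t\,u'B'}{uB} \right) dt.
\end{equation}
Let $\res_D$ denote the sum of the residues at the zeros of $D$ in an algebraic closure.
For $D\,\|\,B$ we define
\[
    \alpha_D(A) =
    \begin{cases}
        \psi(\res_D\eta) & \text{ if } (A,D)=1, \\
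        0 & \text{ otherwise}.
    \end{cases}
\]
Note that $\alpha_{D_1D_2}=\alpha_{D_1}\alpha_{D_2}$ when $(D_1,D_2)=1$.

\begin{proposition} \label{prop:formula}
    There is a function $\ep:\F_q[t]\to\{\pm1,\pm i\}$, depending on $B$, such that
    \begin{equation} \label{eq:mu-formula}
        \mu(A^2+tB^2) = \ep(A)\,\alpha_B(A) \qquad \text{ for all } A.
    \end{equation}
    Furthermore, $\ep(A+z)=\ep(A)$ whenever $\deg z<4\deg B-3\max(\deg A,\deg B)$.
\end{proposition}

\begin{proof}
Let $\cO$ be the ring of integers of the unramified extension of $\Q_2$ with residue field $\F_q$, and let $\Tr$ and $\Nm$ denote the trace and norm from $\cO$ to $\Z_2$.
Replace each coefficient of $A$ and $B$ by its Teichm\"uller representative.
Within this proof, the letters $A$, $B$, $u$, and $\eta$ refer to these lifts.
Let $w=uu'$ and
\[
    \omega = \frac{2w^3-3w^2+w}{u^2-t}\,dt, \qquad \omega_1 = (2uu'^3-3u'^2)\,dt.
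\]
The polynomial $\tilde g=A^2-tB^2$ is a lift of $g$.
The two terms have degrees of opposite parity, so the leading coefficient of $\tilde g$ is $\pm1$ times the square of a unit.
In particular, $\omega$ and $\omega_1$ have expansions at infinity with coefficients in $\cO$.

Both sides of \eqref{eq:mu-formula} vanish unless $g$ is squarefree, so suppose that it is.
Then the roots $x_1,\ldots,x_d$ of $\tilde g$ are integers of an unramified extension, distinct modulo $2$, and the values $B(x_\nu)$ are units.
Frobenius permutes the roots with sign $(-1)^d\mu(g)$.
It follows (this is the argument of \cite{swan}) that $\mathfrak d=\prod_{\nu<\nu'}(x_\nu-x_{\nu'})^2$ is a square in $\cO^\times$ if this sign is $+1$, and that otherwise $\sqrt{\mathfrak d}$ generates the unramified quadratic extension.
In the latter case $\mathfrak d$ is a square times $1+4c$ with $\Tr c$ odd.
So $\Nm\mathfrak d$ is congruent to $1$ or $5$ modulo $8$ in the two cases, and
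\[
    (-1)^d\mu(g) = \chi(\Nm\mathfrak d), \qquad \text{ where } \chi(y)=i^{(\log y)/2}.
\]
Here $\log:\Z_2^\times\to4\Z_2$ is the $2$-adic logarithm, so $\chi$ is trivial on squares and on $-1$.

Since $\tilde g=B^2(u^2-t)$, at each root we have $\tilde g'=-B^2(1-2w)$.
Therefore $\mathfrak d$ equals $\prod_\nu(1-2w(x_\nu))$ up to sign and the square of a unit.
For $y\in\cO[t]/(\tilde g)$, write $T(y)=\Tr\sum_\nu y(x_\nu)$.
We have $\log(1-2w)\equiv-2w-2w^2-4w^4\pmod 8$ and $T(w^4)\equiv T(w)\pmod 2$, so
\[
    \mu(g) = (-1)^d\, i^{T(w-w^2)}.
\]
Now $\omega=(w^2-w)\,d\log(u^2-t)$, and its poles lie among the $x_\nu$, the zeros of $B$, and infinity.
By the residue theorem,
\begin{equation} \label{eq:residue-thm}
    \sum_\nu (w-w^2)(x_\nu) = \res_B\omega + \res_\infty\omega.
\end{equation}

At a zero of $B$ of order $e$, the function $u$ has a pole of order $e$ and $w$ has a pole of order $2e+1$.
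Expand $1/(u^2-t)=\sum_{l\geq0}t^lu^{-2l-2}$.
The terms of $\omega$ that involve $w^3$ and $l\geq4$, or $w^2$ and $l\geq 2$, or $w$ and $l\geq1$, are holomorphic there.
Thus $\omega$ has the same residue as
\[
    \omega_1 + 2\left( \frac{t\,u'^3}{u} + \frac{t^2u'^3}{u^3} + \frac{t^3u'^3}{u^5} \right)dt - 3t\pfrac{u'}{u}^2dt + \frac{u'}{u}\,dt.
\]
We have $\res_B\omega_1=-\res_\infty\omega_1$ because $\omega_1$ has no other poles, and $\res_B(du/u)=-\deg B$.
Also $u'/u+B'/B=A'/A$ is holomorphic at the zeros of $B$, which gives
\[
    \res_B\, t\pfrac{u'}{u}^2dt = -\res_B\, t\pfrac{B'}{B}^2dt - 2\res_B\frac{t\,u'B'}{uB}\,dt.
\]
Apart from $\omega$ itself, each of these differentials has the form $H\,dt/(A^aB^b)$ with $H\in\cO[t]$.
For such a differential, $\res_B$ is the coefficient of $t^{-1}$ in the expansion at infinity of $H\bar A^a/B^b$, where $\bar A\in\cO[t]$ is an inverse of $A$ modulo $B^b$.
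So these residues lie in $\cO$ and are compatible with reduction modulo $2$.
We conclude that \eqref{eq:residue-thm} is congruent modulo $4$ to
\[
    c_B + \res_\infty(\omega-\omega_1) + 2\res_B\eta
\]
for some $c_B\in\cO$ depending only on $B$.
This proves \eqref{eq:mu-formula} with
\[
    \ep(A) = (-1)^{\deg g}\, i^{\Tr(c_B+\res_\infty(\omega-\omega_1))},
\]
an expression that makes sense for every $A$.

It remains to prove the last assertion.
If $\deg A<\deg B$ then $\deg g=2\deg B+1$ and $\res_\infty(\omega-\omega_1)=0$, so $\ep$ is constant on such $A$.
Suppose that $e=\deg A-\deg B\geq0$ and $\deg z<\deg A-4e$.
At infinity we have $u'=O(t^{e-1})$, and $u^2-t$ has degree at least $2e$, so each term of $(\omega-\omega_1)/dt$ is $O(t^{4e-1})$.
Replacing $A$ by $A+z$ preserves $\deg g$ and changes $u$ by $O(t^{e-(4e+1)})$.
It therefore changes each of these terms by $O(t^{-2})$, which does not affect the residue.
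\end{proof}

\subsection{Differences of the local factors}

For a complex-valued function $F$ on an abelian group, let $\Delta_hF(x)=F(x+h)\overline{F(x)}$.
We say that $F$ has \emph{order at most $d$ along} a subgroup $H$ if $\Delta_{h_1}\cdots\Delta_{h_{d-1}}F$ is invariant under translation by $H$ for all $h_1,\ldots,h_{d-1}\in H$.
Functions with this property are closed under products, translations, and complex conjugation.

\begin{lemma} \label{lem:order}
    If $D\,\|\,B$ then $\alpha_D$ has order at most $8$ along $D\,\F_q[t]$.
\end{lemma}

\begin{proof}
On a residue class that is not coprime to $D$, the function $\alpha_D$ vanishes.
So suppose that $(A,D)=1$.
Replacing $A$ by $A+QD$ replaces $u$ by $u+\varphi$, where $\varphi=QD/B$ is holomorphic at each zero $b$ of $D$.
Suppose that $u$ has a pole of order $e$ at $b$.
In each term of \eqref{eq:eta}, expand $(u+\varphi)^{-a}$ as $u^{-a}$ times a power series in $\varphi/u$.
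The factor that multiplies this series has a pole of order at most $2e+3\leq5e$, so only the powers $(\varphi/u)^l$ with $l\leq4$ contribute to the residue.
Hence the residue is a polynomial of total degree at most $7$ in the Taylor coefficients of $\varphi$ at $b$.
These coefficients are additive functions of $Q$, so any seventh difference of $\res_D\eta$ with respect to $Q$ is constant.
\end{proof}

At a simple prime factor of $B$ we can be more precise.
Let $\psi_P$ denote the character of the field $\F_q[t]/(P)$ obtained by composing $\psi$ with the trace to $\F_q$.

\begin{lemma} \label{lem:kloosterman}
    Let $P$ be a prime with $P\,\|\,B$.
    Then $\alpha_P(A)$ depends only on $A$ modulo $P^4$.
    If $P\nmid Q_1Q_2(Q_1+Q_2)$ then there exist $\sigma\in\{\pm1\}$ and $\xi\not\equiv0\pmod P$, independent of $A$, such that
    \[
        \Delta_{Q_1P}\Delta_{Q_2P}\,\alpha_P(A) =
        \begin{cases}
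            \sigma\,\psi_P(\xi/A) & \text{ if } P\nmid A, \\
            0 & \text{ otherwise}.
        \end{cases}
    \]
\end{lemma}

\begin{proof}
Suppose that $P\nmid A$.
Let $b$ be a zero of $P$, put $s=t-b$, and write
\[
    u = \frac cs + u_0+u_1s+u_2s^2+\cdots, \qquad \frac{B'}{B} = \frac1s+\beta+\cdots, \qquad c=\frac{A(b)}{B'(b)}.
\]
In characteristic two we have $u'=cs^{-2}+u_1+u_3s^2+\cdots$, and division gives
\begin{align*}
    \frac{u'}{u} &= \frac1s\left(1+\frac{u_0}{c}s+\frac{u_0^2}{c^2}s^2+\cdots\right), \\
    \frac{u'^3}{u} &= \frac1{s^5}\left(c^2+cu_0s+u_0^2s^2+\Big(\frac{u_0^3}{c}+u_0u_1+cu_2\Big)s^3+\Big(u_1^2+\frac{u_0^4}{c^2}\Big)s^4+\cdots\right).
\end{align*}
The second, third, and fourth terms of \eqref{eq:eta} have residues $1$, $b^3/c^2$, and $1+b(u_0/c+\beta)$.
Adding the residue of the first term, we find that
\begin{equation} \label{eq:simple-residue}
    \res_{t=b}\eta = \frac{u_0^3}{c}+u_0u_1+cu_2+b\left(u_1^2+\frac{u_0^4}{c^2}+\frac{u_0}{c}+\beta\right)+\frac{b^3}{c^2}.
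\end{equation}
This depends only on $c,u_0,u_1,u_2$, and hence only on $A$ modulo $P^4$.

Replacing $A$ by $A+Q_\nu P$ fixes $c$ and adds the Taylor coefficients of $\varphi_\nu=Q_\nu P/B$ to $u_0,u_1,u_2$.
All terms of \eqref{eq:simple-residue} after the first two are constant or additive in $u_0,u_1,u_2$, so they have vanishing second difference.
The second difference of the first two terms is
\[
    \big(\varphi_1\varphi_2(\varphi_1+\varphi_2)\big)(b)\,\frac{B'(b)}{A(b)} + (\varphi_1\varphi_2)'(b).
\]
The coefficient of $1/A(b)$ is nonzero by hypothesis, and the last term does not depend on $A$.
Summing over the conjugates of $b$ completes the proof.
\end{proof}

\section{Averaging over directions} \label{sec:directions}

In this section we reduce Theorem~\ref{thm:chowla} to an estimate for sums over cosets on which Proposition~\ref{prop:formula} applies with conveniently factored $B$.
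We use $\E$ to denote the average over a finite set, and all implied constants may depend on $q$ and $k$.
We may assume that $n$ is large and that $\nu_1=1$.
Let
\[
    G(f) = \prod_{i=1}^k\mu(a_if+h_i)^{\nu_i}
\]
and
\begin{equation} \label{eq:parameters}
    m = \left\lfloor\frac{n}{200k^2}\right\rfloor, \qquad L=15km, \qquad N=\lfloor n/2\rfloor-(k+3)m.
\end{equation}
With $\delta=2^{-16k-4}/(200k^2)$, the hypotheses of the theorem give $\deg a_i\leq m$ and $\deg h_i\leq n+m$.

\subsection{The cosets and their weights}

For $j\in\F_q[t]$ with $\deg j<m$, let
\[
    \kappa_j = 1+tj^2, \qquad C_j=\kappa_ja_1\cdots a_k, \qquad V_j=\{\kappa_jC_j^2z^2:\deg z<N\}.
\]
We have $\deg\kappa_j<2m$ and $\deg C_j\leq(k+2)m$.
So $V_j$ is a group of polynomials of degree less than $n$, and $\M_n$ is a union of cosets of $V_j$.
Every derivative is a square, so we can define $W_{i,j}(f)$ by
\[
    W_{i,j}(f)^2 = \big(a_i\kappa_j(a_if+h_i)\big)'.
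\]
Then $W_{i,j}$ is constant on cosets of $V_j$, and $\deg W_{i,j}(f)\leq n/2+2m$ for $f\in\M_n$.
If we write $f=X^2+tY^2$ and $a_ih_i=x_i^2+ty_i^2$, then
\begin{equation} \label{eq:W}
    W_{i,j}(f) = a_i(Y+jX)+y_i+jx_i.
\end{equation}

For $i\geq2$, the polynomial
\[
    c_{i,j} = a_iW_{1,j}(f)+a_1W_{i,j}(f) = (a_iy_1+a_1y_i)+j(a_ix_1+a_1x_i)
\]
does not depend on $f$.
The two expressions in parentheses do not both vanish, since that would imply $a_ih_1=a_1h_i$.
So $c_{i,j}=0$ for at most one $j$.
Let $\mathcal J$ be the set of $j$ with $\deg j<m$ and $c_{2,j}\cdots c_{k,j}\neq0$; then $\#\mathcal J\gg q^m$.

For $j\in\mathcal J$, let $\mathcal P_j$ be the set of primes of degree $m$ that do not divide $C_jc_{2,j}\cdots c_{k,j}$.
Only $O(1)$ primes are excluded, so $\#\mathcal P_j\gg q^m/m$.
Choose disjoint sets $\mathcal L_1,\ldots,\mathcal L_k$ of primes of degree $L$, each of size $\gg q^L/L$, and define
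\[
    w_j(f) = \#\{P\in\mathcal P_j : P\,\|\,W_{1,j}(f)\}\ \prod_{i=1}^k\#\{\ell\in\mathcal L_i : \ell\,\|\,W_{i,j}(f)\}.
\]
The function $w_j$ is constant on cosets of $V_j$, and $w_j\ll1$ since $m\gg n$.
The following estimate is proved in Section~\ref{sec:vdc}.

\begin{proposition} \label{prop:coset}
    Let $j\in\mathcal J$ and $f\in\M_n$.
    Suppose that $w_j(f)\neq0$ and that $\deg W_{i,j}(f)\geq0.49n$ for all $i$.
    Then
    \[
        \E_{v\in V_j}G(f+v) \ll q^{-m/2^{16k+4}}.
    \]
\end{proposition}

To make use of this, we show that an average of the weights $w_j$ is nearly constant.

\begin{lemma} \label{lem:variance}
    Let $\rho_j=\E_{f\in\M_n}w_j(f)$ and $w=\E_{j\in\mathcal J}w_j/\rho_j$.
    Then $\rho_j\gg n^{-k-1}$ and
    \[
        \E_{f\in\M_n}(w(f)-1)^2 \ll n^{k+1}q^{-m}.
    \]
\end{lemma}

\begin{proof}
If $\deg M\leq n/2$ then $f\in\M_n$ is uniformly distributed modulo $M^2$, so $(X,Y)$ is uniformly distributed modulo $M$.
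By \eqref{eq:W}, $w_j$ is a sum over tuples $(P,\ell_1,\ldots,\ell_k)$ of indicator functions of conditions on $Y+jX$ modulo $(P\ell_1\cdots\ell_k)^2$.
The primes in each tuple are distinct, and they do not divide any $a_i$.
Therefore
\[
    \rho_j = \#\mathcal P_j\,(q^{-m}-q^{-2m})\prod_{i=1}^k\#\mathcal L_i\,(q^{-L}-q^{-2L}) \gg n^{-k-1}.
\]
Now let $j\neq j'$.
Each term of $w_jw_{j'}$ involves a modulus $M$ of degree at most $4(m+kL)\leq n/2$.
All prime factors of $M$ have degree at least $m$, so $j-j'$ is invertible modulo $M$.
Thus $Y+jX$ and $Y+j'X$ are independent modulo $M$, and $\E w_jw_{j'}=\rho_j\rho_{j'}$.
Only the terms $j=j'$ contribute to the variance of $w$, and for these we have $\E w_j^2/\rho_j^2\ll1/\rho_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chowla}}

By Lemma~\ref{lem:variance} and the Cauchy--Schwarz inequality,
\[
    \E_{f\in\M_n}G(f) = \E_{j\in\mathcal J}\ \E_{f\in\M_n}\frac{w_j(f)}{\rho_j}\,\E_{v\in V_j}G(f+v) + O\big(n^{k+1}q^{-m/2}\big).
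\]
For fixed $X$, the polynomial $Y$ takes $q^{\lfloor n/2\rfloor}$ values, and these give distinct values of $W_{i,j}(f)$.
So the proportion of $f$ with $\deg W_{i,j}(f)<0.49n$ for some $i$ is $O(q^{-n/100})$, and these $f$ contribute $O(n^{k+1}q^{-n/100})$.
To the remaining $f$ we apply Proposition~\ref{prop:coset}.
Since $w_j/\rho_j$ is nonnegative with mean $1$, we obtain
\[
    \E_{f\in\M_n}G(f) \ll q^{-m/2^{16k+4}} \ll q^{-\delta n},
\]
which is the assertion of the theorem. \qed

\subsection{Proof of Corollary~\ref{cor:liouville}}

Expanding the product $\prod_i\frac12(1+\sigma_i\lambda(f+h_i))$, we see that it suffices to bound $\sum_f\prod_i\lambda(f+h_i)$ for each $k\geq1$.
Let $\delta$ be as in Theorem~\ref{thm:chowla} and let $E=\lfloor\delta n/4k\rfloor$.
We have $\lambda(g)=\sum_{d^2\mid g}\mu(g/d^2)$, where $d$ is monic, and exactly one term of this sum is nonzero.
So restricting to $\deg d\leq E$ in each factor introduces an error $O(q^{n-E})$.

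Fix $d_1,\ldots,d_k$ of degree at most $E$, and let $M$ be the least common multiple of the $d_i^2$.
The conditions $d_i^2\mid f+h_i$ are either inconsistent, or they say that $f=Mf_1+r$ with $r$ fixed, $\deg r<\deg M$, and $f_1\in\M_{n-\deg M}$.
Since $\deg M\leq\delta n/2$, the linear forms $(Mf_1+r+h_i)/d_i^2$ in $f_1$ satisfy the hypotheses of Theorem~\ref{thm:chowla}.
There are $O(q^{\delta n/4})$ choices of the $d_i$, so the sum is $O(q^{(1-3\delta/4)n}+q^{n-E})$. \qed

\section{Van der Corput's method for the local factors} \label{sec:vdc}

In this section we prove Proposition~\ref{prop:coset}.
The first lemma removes factors of bounded order from an average.
For $\mathbf h=(h_1,\ldots,h_s)$ we write $\Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_s}$.

\begin{lemma} \label{lem:vdc}
    Let $F,E_1,\ldots,E_r$ be functions on a finite abelian group, all bounded by $1$.
    Suppose that $E_\nu$ has order at most $d_\nu$ along a subgroup $H_\nu$, and let $s=d_1+\cdots+d_r$.
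    Then
    \[
        \Big|\E_x F(x)E_1(x)\cdots E_r(x)\Big|^{2^s} \leq \E_{\mathbf h\in H_1^{d_1}\times\cdots\times H_r^{d_r}}\Big|\E_x\Delta_{\mathbf h}F(x)\Big|.
    \]
\end{lemma}

\begin{proof}
If $E$ is $H$-invariant and bounded by $1$, then the Cauchy--Schwarz inequality gives
\begin{equation} \label{eq:cs}
    \Big|\E_xF(x)E(x)\Big|^2 = \Big|\E_xE(x)\E_{h\in H}F(x+h)\Big|^2 \leq \E_{h\in H}\E_x\Delta_hF(x).
\end{equation}
For $r=1$, apply \eqref{eq:cs} $d_1-1$ times with $E=1$, and then once more with $E$ equal to the resulting difference of $E_1$, which is $H_1$-invariant.
At each step we use the Cauchy--Schwarz inequality in the variables already introduced.
The general case follows by induction, because $\Delta_hE_\nu$ again has order at most $d_\nu$ along $H_\nu$.
\end{proof}

We need the following form of Weil's bound (see \cite{weil} and \cite[Theorem~2]{MM}).
Let $\Psi$ be a nontrivial additive character of a finite field $\F$ of any characteristic.
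If $z_1,\ldots,z_r\in\F$ are distinct and $\xi_1,\ldots,\xi_r\in\F^\times$, with $r\geq1$, then
\begin{equation} \label{eq:weil}
    \Bigg|\sum_{x\in\F\setminus\{-z_1,\ldots,-z_r\}}\Psi\left(\frac{\xi_1}{x+z_1}+\cdots+\frac{\xi_r}{x+z_r}\right)\Bigg| \leq 2r\sqrt{\#\F}.
\end{equation}

\begin{lemma} \label{lem:uniform}
    Let $P$ be a prime with $P\,\|\,B$, and let $s\geq1$.
    Then
    \[
        \E_{h_1,\ldots,h_s\bmod P^4}\ \Big|\E_{A\bmod P^4}\Delta_{\mathbf h}\alpha_P(A)\Big| \ll_s |P|^{-1/8}.
    \]
\end{lemma}

\begin{proof}
Apply \eqref{eq:cs} twice, with $E=1$ and with $H$ the group of multiples of $P$.
This shows that the fourth power of the left-hand side is at most
\[
    \E_{\mathbf h}\ \E_{Q_1,Q_2\bmod P^3}\Big|\E_{A\bmod P^4}\Delta_{\mathbf h}\Delta_{Q_1P}\Delta_{Q_2P}\,\alpha_P(A)\Big|.
\]
Outside a proportion $O_s(|P|^{-1})$ of the choices of $\mathbf h,Q_1,Q_2$, we have $P\nmid Q_1Q_2(Q_1+Q_2)$, and the $2^s$ subset sums $z$ of $h_1,\ldots,h_s$ are distinct modulo $P$.
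For such choices, Lemma~\ref{lem:kloosterman} shows that the function being averaged equals $\pm\psi_P(\sum_z\xi/(A+z))$ away from the poles, and zero at the poles.
By \eqref{eq:weil}, its average is $O_s(|P|^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coset}]
We drop the subscript $j$ and write $W_i=W_{i,j}(f)$.
Since $w_j(f)\neq0$, there are primes $P\in\mathcal P_j$ and $\ell_i\in\mathcal L_i$ with $P\,\|\,W_1$ and $\ell_i\,\|\,W_i$.
None of them divides $C$.
Also $P\nmid W_i$ for $i\geq2$, because $P\nmid c_{i,j}$.

We first put each factor of $G$ into the form required by Proposition~\ref{prop:formula}.
Fix $i$ for the moment.
At the point $f+\kappa C^2z^2$, the $i$-th linear form takes the value
\[
    g(z) = g(0)+Kz^2, \qquad \text{ where } K=a_i\kappa C^2 \text{ and } \deg K\leq9km.
\]
Every prime that divides $K$ divides it at least twice.
Let $d=(g(0),K)$.
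If $d$ is not squarefree then $G$ vanishes on the coset, and we are done.
Otherwise $g(z)/d$ is coprime to $K$ for every $z$.
Write $K/d=K_0K_1^2$ with $K_0$ squarefree.
Then
\[
    \mu(g(z)) = \mu(d)\mu(K_0)\,\mu\big(K_0g(z)/d\big)
\]
and
\[
    K_0g(z)/d = A_i(z)^2+tB_i^2, \qquad A_i(z)=A_i(0)+K_0K_1z,
\]
with $B_i$ independent of $z$.
Multiplying the last identity by $(K_1d)^2$ and differentiating, we obtain $(K_1dB_i)^2=(Kg)'=(CW_i)^2$.
Thus
\begin{equation} \label{eq:B}
    K_1d\,B_i = CW_i.
\end{equation}

By \eqref{eq:B}, the polynomials $B_i$ and $W_i$ have the same valuation at every prime not dividing $C$.
So we can write
\[
    B_1=P\ell_1D_1 \qquad \text{ and } \qquad B_i=\ell_iD_i \quad (i\geq2),
\]
where the factors of each $B_i$ are pairwise coprime and $P$ divides none of the $\ell_i$ or $D_i$.
From \eqref{eq:parameters} and \eqref{eq:B} we find that
\[
    \deg D_i \leq (k+2)m+(n/2+2m)-L \leq N-4m,
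\]
and also $\deg\ell_i=L\leq N-4m$.
It follows that for each $D\in\{1,\ell_1,D_1,\ldots,\ell_k,D_k\}$ the set
\[
    H_D=\{DQ:\deg Q<4m\}
\]
is a subgroup of $\{z:\deg z<N\}$.
Each $H_D$ maps bijectively onto $\F_q[t]/(P^4)$.

Now apply Proposition~\ref{prop:formula} with $B=B_i$, and denote the resulting functions by $\ep^{(i)}$ and $\alpha^{(i)}_D$.
We get
\begin{equation} \label{eq:G-factored}
    G(f+\kappa C^2z^2) = \pm\,\alpha^{(1)}_P(A_1(z)) \prod_{i=1}^k \Big(\ep^{(i)}(A_i(z))\,\alpha^{(i)}_{\ell_i}(A_i(z))\,\alpha^{(i)}_{D_i}(A_i(z))\Big)^{\nu_i},
\end{equation}
where the sign does not depend on $z$.
By Lemma~\ref{lem:order}, the factors indexed by $\ell_i$ and $D_i$ have order at most $8$ along $H_{\ell_i}$ and $H_{D_i}$, respectively.
For the factors $\ep^{(i)}$, note that $\deg B_i\geq0.49n-9km$ by \eqref{eq:B}, while $A_i(z)$ and $B_i$ both have degree at most $\frac12(n+10km)$.
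Hence
\[
    4\deg B_i-3\max(\deg A_i(z),\deg B_i) \geq 0.46n-51km \geq 13km.
\]
Translating $z$ by an element of $H_1$ changes $A_i(z)$ by a polynomial of degree less than $13km$.
So by Proposition~\ref{prop:formula}, the product of the factors $\ep^{(i)}$ has order at most $1$ along $H_1$.

We apply Lemma~\ref{lem:vdc} to \eqref{eq:G-factored} with $F(z)=\alpha_P^{(1)}(A_1(z))$ and $s=16k+1$.
The variable $z$ and the $s$ differencing variables are independent and uniformly distributed modulo $P^4$.
Since $P\nmid C$, the map $z\mapsto A_1(z)$ is an affine bijection modulo $P^4$.
Therefore Lemma~\ref{lem:uniform} gives
\[
    \Big|\E_{v\in V_j}G(f+v)\Big|^{2^{16k+1}} \ll |P|^{-1/8} = q^{-m/8},
\]
and the proposition follows.
\end{proof}

\section{Kloosterman fractions over the integers} \label{sec:integers}

In this section we prove Theorem~\ref{thm:integers} by the same method.
The local factors are now periodic, so one difference suffices to remove each of them.
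The role of multiplication by $\kappa_j$ is played by the reciprocity law
\[
    \langle m,n\rangle+\langle n,m\rangle = \frac1{mn} \quad \text{ in } \R/\Z.
\]
Since $\langle n,m\rangle$ depends only on $n$ modulo $m$, this gives
\begin{equation} \label{eq:shear}
    \langle m,n\rangle = \langle m,n+jm\rangle+O\pfrac1{mn} \qquad \text{ for all } j\geq0.
\end{equation}

Assume that $r_1\neq0$ and that $X$ is large, and let $Z=X^{1/100k}$.
Let $G(m,n)$ denote the summand in Theorem~\ref{thm:integers}, extended by zero to the pairs excluded by the star.
For an integer $j\in(Z/2,Z]$, put
\[
    y=n+jm \qquad \text{ and } \qquad y_i=y+b_i+ja_i.
\]
Let $\mathcal J$ be the set of those $j$ for which $y_i\neq y_1$ for all $i\geq2$; at most $k-1$ values are excluded.
Let $\mathcal P$ be the set of primes in $(Z^2,2Z^2]$, and divide the primes in $(Z^5,2Z^5]$ into sets $\mathcal L_1,\ldots,\mathcal L_k$ whose sizes differ by at most one.
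Define
\[
    w_j(m,n) = \#\{P\in\mathcal P:P\,\|\,y_1\}\ \prod_{i=1}^k\#\{\ell\in\mathcal L_i:\ell\,\|\,y_i\}.
\]
This is $O(1)$, and for fixed $j$ it depends only on $y$.
Let
\[
    \rho = \sum_{P\in\mathcal P}\left(\frac1P-\frac1{P^2}\right)\prod_{i=1}^k\sum_{\ell\in\mathcal L_i}\left(\fr1\ell-\frac1{\ell^2}\right) \gg (\log X)^{-k-1}.
\]
If $j\neq j'$ then $j-j'$ is invertible modulo all of these primes.
The product $w_jw_{j'}$ is a sum of $O(Z^{10k+4})$ indicator functions of congruence conditions, each with modulus $O(Z^{20k+8})$.
So, averaging over $X<m,n\leq2X$, we have $\E w_j=\rho+O(X^{-1/2})$ and $\E w_jw_{j'}=\rho^2+O(X^{-1/2})$.
As in Section~\ref{sec:directions}, it follows that
\begin{equation} \label{eq:Z-weighted}
    \E G \ll (\log X)^{k+1}\Big(Z^{-1/2}+\max_{j\in\mathcal J}\big|\E Gw_j\big|\Big).
\end{equation}

Fix $j\in\mathcal J$ and change variables from $(m,n)$ to $(m,y)$.
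There are $O(ZX)$ values of $y$, and for each of them $m$ runs over an interval $I$ of length at most $Y=3X/Z$.
By \eqref{eq:shear}, up to an error $O(X^{-2})$ we have
\[
    G(m,n) = \prod_{i=1}^k\mathbf 1_{(m+a_i,y_i)=1}\,e\big(r_i\langle m+a_i,y_i\rangle\big).
\]
Suppose that $w_j\neq0$ at $y$.
Then $y_1=P\ell_1D_1$ and $y_i=\ell_iD_i$ for $i\geq2$, where the factors of each $y_i$ are pairwise coprime.
Since $0<|y_i-y_1|\ll Z$ for $i\geq2$, the prime $P$ divides none of the $\ell_i$ or $D_i$.
Furthermore, $P\ell_i\leq Y$ and $PD_i\leq Y$.
By the Chinese remainder theorem, the product above equals
\[
    \beta(m)E_1(m)\cdots E_{2k}(m), \qquad \beta(m)=\mathbf 1_{P\nmid m+a_1}\,e\bigg(\frac{\xi\,\overline{(m+a_1)}}{P}\bigg),
\]
where $P\nmid\xi$ and the $E_\nu$ are bounded by $1$, with periods $T_1,\ldots,T_{2k}$ equal to $\ell_1,D_1,\ldots,\ell_k,D_k$.

Suppose that $F$ is supported on an interval of length $Y$, and that $E$ is bounded by $1$ and has period $T\leq Y/P$.
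Shifting $m$ by $uT$ for $0\leq u<P$ and applying the Cauchy--Schwarz inequality, we get
\[
    \Big|\frac1Y\sum_mF(m)E(m)\Big|^2 \ll \E_{0\leq u,u'<P}\Big|\frac1Y\sum_mF(m+uT)\overline{F(m+u'T)}\Big|.
\]
We apply this $2k$ times to obtain
\[
    \Big|\frac1Y\sum_{m\in I}\beta E_1\cdots E_{2k}\Big|^{4^k} \ll \E_{\mathbf u,\mathbf u'}\Big|\frac1Y\sum_{m\in I'}\ \prod_z\beta^{\pm}(m+z)\Big|.
\]
Here $I'$ is an interval of length at most $Y$ depending on $\mathbf u$ and $\mathbf u'$, the shift $z$ runs over the $4^k$ sums $\sum_\nu v_\nu T_\nu$ with $v_\nu\in\{u_\nu,u_\nu'\}$, and each $\beta^\pm$ is $\beta$ or $\bar\beta$.
The $T_\nu$ are coprime to $P$, so the shifts $z$ are distinct modulo $P$ outside a proportion $O(1/P)$ of the choices of $\mathbf u,\mathbf u'$.
When they are distinct, splitting $I'$ into complete periods and using \eqref{eq:weil} shows that the inner sum is $O(YP^{-1/2}+P)$.
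Hence the sum over $m\in I$ is $O(YZ^{-1/4^k})$.
Summing over $y$ gives $\E Gw_j\ll Z^{-1/4^k}$, and Theorem~\ref{thm:integers} follows from \eqref{eq:Z-weighted}. \qed

\end{document}
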